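\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorems}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\bF}{\mathbf F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}

\title{Limit laws in the lattice problem:\\ the case of a polytope and a random rotation}
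\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a polytope $P\subset\R^d$ with $d\ge2$, a vector $X$ and a unimodular lattice $L$, and let $k$ be a random rotation. We prove that the number of points of $kL$ in $tP+X$, minus the volume and divided by $(\log t)^{d-1}$, converges to a nondegenerate centred Cauchy law, and we compute its scale. No genericity is required of $P$, $X$ or $L$. The same law follows for a random lattice, with or without a random translation. This extends a theorem of Trevisan on randomly translated parallelograms in a random planar lattice.
\end{abstract}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Fixons un polytope $P\subset\R^d$, un vecteur $X$ et un r\'eseau unimodulaire $L$. Si $k$ est une rotation al\'eatoire, l'\'ecart entre le nombre de points de $kL$ dans $tP+X$ et le volume, divis\'e par $(\log t)^{d-1}$, tend vers une loi de Cauchy non d\'eg\'en\'er\'ee, dont le param\`etre est explicite. Le cas d'un r\'eseau al\'eatoire en d\'ecoule.
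\end{abstract}

\section{Introduction}

Let $d\ge2$, let $\mathscr S_d$ be the space of unimodular lattices of $\R^d$, and let $\mu_d$ be its Haar probability measure. Given a bounded measurable set $P$, a vector $X$ and $L\in\mathscr S_d$, we study, for large $t$, the error
\[
\cR(tP+X,L)=\#\big((tP+X)\cap L\big)-t^d\Vol(P).
\]
For a disc this is the circle problem of Gauss. Here $P$ is a \emph{polytope}, by which we mean a finite union of $d$-dimensional convex polytopes with disjoint interiors.

The error can be of order $t^{d-1}$ when a facet is parallel to a lattice hyperplane, but it is usually far smaller. Khinchin \cite{Kh} proved the bound $O((\log t)^{1+\epsilon})$ for almost every rotation of a polygon. Skriganov \cite{Sk} obtained $O((\log t)^{d-1+\epsilon})$ for polytopes and almost every lattice. In the plane, Aggarwal and Gorodnik \cite{AG} recently found the exact criterion for such almost sure bounds.

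These results concern the worst values of $t$. The study of the law of the error at a given large time goes back to Kesten \cite{Ke}, who found a Cauchy limit for the discrepancy of a random circle rotation with a random starting point. Dolgopyat and Fayad \cite{DF} extended this to toral translations and randomly deformed boxes. For the lattice problem, the closest earlier result is the following.

\begin{theorems}[Trevisan \cite{Tr}]
Let $d=2$ and let $P$ be a parallelogram. If $L$ has a smooth bounded density on $\mathscr S_2$ and $X$ has a smooth density on $\R^2/L$, then $\cR(tP+X,L)/\log t$ converges in law to a centred Cauchy distribution.
\end{theorems}

We treat every dimension and every polytope. We also fix the translation and the shape of the lattice, so that only its orientation is random. Write $\mathrm{Cauchy}(\sigma)$ for the law with characteristic function $e^{-\sigma|u|}$. Call two lattices \emph{related} if a real multiple of one is commensurable with the other. Call $(P,L)$ \emph{exceptional} if $d=2$ and there is a rotation $r\ne\pm I$, taking the direction of one edge to that of another, such that $rL$ is related to $L$.

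\begin{theorem}\label{main}
Let $d\ge2$, let $P\subset\R^d$ be a polytope, $X\in\R^d$ and $L\in\mathscr S_d$. There is $\sigma>0$ such that, whenever $k$ has an absolutely continuous law on $SO(d)$,
\[
\frac{\cR(tP+X,kL)}{(\log t)^{d-1}}\ \xrightarrow[t\to\infty]{\ \mathcal L\ }\ \mathrm{Cauchy}(\sigma).
\]
If $(P,L)$ is not exceptional, and in particular if $d\ge3$, then $\sigma$ is the number $\sigma(P,X)$ in \eqref{scale}, which does not depend on $L$.
\end{theorem}

To give the scale we need some notation. A \emph{flag} is a chain $\bF=(F_0\subset\dots\subset F_d)$ of faces of one of the convex pieces of $P$, with $\dim F_j=j$. Let $v_\bF$ be the vertex $F_0$, let $n_j$ be the outer unit normal of $F_{j-1}$ in $F_j$, and put $\varepsilon_\bF=\det(n_1,\dots,n_d)$. The \emph{direction} of $\bF$ is the sequence $V$ of subspaces $V_j=\mathrm{span}(n_1,\dots,n_j)$, and we write $\bF\parallel V$. On $\fa=\{s\in\R^d:\sum s_j=0\}$ we use the measure $ds_1\cdots ds_{d-1}$, and we set
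\[
\cC=\{s\in\fa:-1\le s_1\le\dots\le s_d\},\qquad \cC_p=\{s\in\cC:s_p<0<s_{p+1}\}.
\]
Let $B_d$ be the $d$-th Bernoulli polynomial, extended from $[0,1)$ to a function on $\TT=\R/\Z$. Let $\vartheta$ be a Haar-random homomorphism to $\TT$ from the group generated by the vertices, and let $U$ be an independent uniform point of $\TT$. Then
\begin{equation}\label{scale}
\sigma(P,X)=\frac{2^{d-2}\pi}{\zeta(d)\,d!}\sum_V\sum_{p=1}^{d-1}|\cC_p|\;
\mathbf E\,\Big|\sum_{\bF\parallel V}\varepsilon_\bF\,B_d\big(\vartheta(v_\bF)+U\one_{X\notin V_p}\big)\Big|.
\end{equation}
This takes the same value $\sigma(P)$ for all $X$ that are parallel to no facet. In the exceptional case the scale is given by \eqref{scale2} below, and it can differ from \eqref{scale}.

\begin{corollary}\label{cor}
If $X$ is fixed and the law of $L$ is absolutely continuous with respect to $\mu_d$, then $\cR(tP+X,L)/(\log t)^{d-1}$ converges in law to $\mathrm{Cauchy}(\sigma(P,X))$. If the law of $(L,X)$ is absolutely continuous on $\mathscr S_d\times\R^d$, the limit is $\mathrm{Cauchy}(\sigma(P))$. For a parallelogram, $\sigma(P)=2/(3\pi)$.
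\end{corollary}

Lifting $X$ to the Voronoi cell of $L$, we recover Trevisan's theorem with an explicit constant.

The outline of the proof comes from earlier work. Following Skriganov, we expand $\cR$ as a sum over flags and over vectors $\xi$ of the dual lattice, with denominators $\xi_1\cdots\xi_d$. This leads to a simpler sum $S$, whose limit law is Theorem \ref{model}. As in \cite{Ke,DF,Tr}, a few small denominators dominate, and they behave like a Poisson process.

Two tools of \cite{DF,Tr} are not available here. Parseval's identity needs a random translation, and mixing on $\mathscr S_d$ does not directly control the phases along the null set $SO(d)L$. We replace both by Proposition \ref{decor}. It rests on a bound for the mean number of points of $kL$ in a small box placed anywhere in space (Lemma \ref{box}). The idea of separating observables by the speed at which they vary along a well-chosen one-parameter group is taken from \cite{DF}; see also \cite{BEG}.

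Sections 2 and 3 contain the preliminaries, on probability and on lattices. Section 4 treats $S$. Section 5 reduces $\cR$ to $S$ and proves Theorem \ref{main} and Corollary \ref{cor}.

\section{Probabilistic preliminaries}

Throughout the paper,
\[
T=\log t,\qquad N=T^{d-1},\qquad \Delta=\sqrt T,\qquad e(x)=e^{2\pi\ii x}.
\]
The symbols $\PP$, $\E$ and $\|\cdot\|_p$ refer to the Haar probability on $K=SO(d)$. Implied constants may depend on the fixed data, but never on $t$. A quantity is \emph{negligible} if it is $O(e^{-c\Delta})$ for some $c>0$. Multiplication by a power of $T$ preserves this property. We write $o_\PP(N)$ for a variable whose quotient by $N$ tends to $0$ in probability.

The Cauchy law will come from the identity
\begin{equation}\label{cauchy}
\int_\R\big(1-\cos(a/x)\big)\,dx=\pi|a|,
\end{equation}
and from the following criterion for Poisson behaviour, a relative of \cite[Section 6]{DF}.

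For each $t$, suppose given $O(N)$ \emph{cells} $j$, each with a random finite set $\cZ_j$ of cardinality $W_j$. Suppose given a totally ordered set $I$ of \emph{modes}, with $O(1)$ modes per cell. The mode $i$ belongs to the cell $j(i)$ and carries a random function $h_i:\cZ_{j(i)}\to\mathbb C$. For an initial segment $A$ of $I$, put
\[
\Pi_A^j=\prod_{\xi\in\cZ_j}\Big(1+\sum_{i\in A,\ j(i)=j}h_i(\xi)\Big),\qquad \Pi_A=\prod_j\Pi_A^j,\qquad F_i=\sum_{\xi\in\cZ_{j(i)}}h_i(\xi).
\]
For each $i$, let $A_i$ be an initial segment consisting of predecessors of $i$. Let $J_i$ be the set of cells of the modes $i'\le i$ that are not in $A_i$. Finally, let $g$ be a fixed bounded variable with $\E g=1$, and put $G_i=g\prod_{j\ne j(i)}\Pi^j_{A_i}$.

\begin{lemma}\label{telescope}
Assume that every factor of every $\Pi^j_A$ has modulus at most $1$, and that, uniformly in $i$ and $j$:
\begin{itemize}
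\item[(h1)] $\E W_j=O(1/N)$ and $\#J_i=o(N)$;
\item[(h2)] $\sum_i\E\big[W_{j(i)}\big(\sum_{j\in J_i}W_j-1\big)\big]\to0$;
\item[(h3)] $\E[F_iG_i]=p_i\,\E G_i+o(1/N)$ for some numbers $p_i=O(1/N)$.
\end{itemize}
Then $\E[g\Pi_I]=\exp(\sum_ip_i)+o(1)$.
\end{lemma}

\begin{proof}
Let $A$ be the set of predecessors of $i$, let $A^+=A\cup\{i\}$, and put $j=j(i)$. We have $|h_i|\le2$, and $\Pi^j_{A^+}-\Pi^j_A=F_i$ when $W_j\le1$. So this equality always holds up to $O(W_j(W_j-1))$. Next, $g\prod_{j'\ne j}\Pi_A^{j'}$ differs from $G_i$ by $O(\sum_{j'\in J_i\setminus\{j\}}W_{j'})$. Hence $\E[g\Pi_{A^+}]-\E[g\Pi_A]$ equals $\E[F_iG_i]$, up to a constant times the $i$-th term in (h2).

By (h1), $\E G_i=\E[g\Pi_A]+o(1)$. By (h3) we conclude that $\E[g\Pi_{A^+}]=(1+p_i)\E[g\Pi_A]+r_i$, with $\sum|r_i|\to0$. Since $\sum|p_i|=O(1)$ and $\sum|p_i|^2\to0$, iteration gives the result.
\end{proof}

\section{Preliminaries on lattices}

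Fix a lattice $\Lambda$, with dual $\Lambda^*$, and an orthonormal frame $(e_j)$ in which all coordinates are taken. Put
\[
\Num\xi=\xi_1\cdots\xi_d,\qquad s(\xi)=\Big(\log|\xi_j|-\tfrac1d\log|\Num\xi|\Big)_j\in\fa,\qquad a_s=\mathrm{diag}(e^{s_j}).
\]
Almost surely, no nonzero vector of $k\Lambda$ has a zero coordinate. A \emph{box} is a product of intervals. It is \emph{dyadic} if each interval is of the form $\pm[2^n,2^{n+1}]$.

\subsection{Mean values over the rotations}

\begin{lemma}\label{box}
Let $\alpha=\frac{d-1}{d+1}$. For every box $D$ of volume $v$, wherever it is placed,
\[
\E\,\#\big(k\Lambda\cap D\setminus\{0\}\big)\ll_\Lambda v+v^\alpha .
\]
If $D$ is dyadic, or centred at $0$, the bound is $O_\Lambda(v)$.
\end{lemma}

\begin{proof}
We use Landau's theorem \cite{La} (see also \cite{Hl}): for $r\gg1$, the number of points of $\Lambda$ of norm at most $r$ is $c_\Lambda r^d+O(r^{d-2+2/(d+1)})$.

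Suppose first that the $j$-th side of $D$ has length $l_j$ and lies in $\pm[\delta_j,2\delta_j]$. Put $r=\max\delta_j$ and $h=\max l_j\delta_j$. We may assume $r\gg1$, since otherwise $D$ misses $k\Lambda\setminus\{0\}$.

Let $p$ be the density of the image of Lebesgue measure on $D$ under $x\mapsto|x|^2$. It is a convolution of $d$ functions, each equal to $1/(2\sqrt u)$ on an interval and to $0$ elsewhere. The $j$-th one has integral $l_j$ and total variation at most $1/\delta_j$. So $p$ is continuous, is supported in $[r^2,4dr^2]$, has integral $v$, and has total variation at most $v/h$. In polar coordinates, $\PP(kx\in D)=c_d|x|^{2-d}p(|x|^2)$. Summing over $x\in\Lambda$ by parts, we obtain
\begin{equation}\label{shell}
\E\,\#(k\Lambda\cap D)\ll v+r^{2/(d+1)}v/h .
\end{equation}
One of the $l_j$ is at most $h/r$, and all are at most $\sqrt h$ because $l_j\le\delta_j$. Hence $rv\le h^{(d+1)/2}$, and the last term of \eqref{shell} is at most $v^\alpha$.

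For a general box, cut each side at the points $\pm2^n$. A side of length $l$ has $O(1)$ pieces with length in $(2^{-m-1}l,2^{-m}l]$ for each $m\ge0$. So the bounds for the pieces add up to $O(v+v^\alpha)$.

For a dyadic box $h=r^2$, and \eqref{shell} is $O(v)$. Up to the coordinate hyperplanes, a centred box is covered by dyadic boxes of total volume $O(v)$.
\end{proof}

A \emph{slab} is a set $\{s\in\fa:|\lambda(s)-c|\le C\Delta\}$. Here $\lambda$ belongs to a fixed finite set of nonzero linear forms, $C$ is fixed, and $c$ is arbitrary. A slab contains $O(N\Delta/T)$ points of $\fa_\Z=\fa\cap\Z^d$ of norm $O(T)$.

\begin{lemma}\label{slab}
The sum of $1/|\Num\xi|$ over the nonzero $\xi\in k\Lambda$ with $|\xi|\le t^d$ and $|\Num\xi|\le T^2$ is $O(NT)$ with probability tending to $1$. The part of this sum where $s(\xi)$ lies in a given slab is $o_\PP(N)$.
\end{lemma}

\begin{proof}
There are $O((T+|m|)^{d-1})$ dyadic boxes of volume $2^m$ that meet the ball $|\xi|\le t^d$. By Lemma \ref{box}, with probability $1-O(1/T)$ no $\xi$ in this ball has $|\Num\xi|<T^{-d}$. This leaves $O(\log T)$ values of $m$, and each box contributes $O(1)$ to the mean of the sum. There are $O(N\log T)$ such boxes in all, and $O(N\Delta\log T/T)$ for a slab. Markov's inequality concludes.
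\end{proof}

\begin{lemma}\label{pairs}
\emph{(a)} Let $D,D'$ be centred boxes whose side lengths are nondecreasing in $j$. The mean number of linearly independent pairs of primitive vectors of $k\Lambda$ in $D\times D'$ is $O(\Vol D\,\Vol D')$.

\emph{(b)} If $s_1\le\dots\le s_d$ and $Q\ge1$, the number of primitive vectors of $k\Lambda$ in $a_s[-Q,Q]^d$ has $L^{5/2}$ norm $O(Q^d)$.
\end{lemma}

\begin{proof}
We may assume $\Lambda$ unimodular. We thicken the orbit, as in \cite{EM}. Let $b$ range over a compact neighbourhood of the identity in the lower triangular subgroup of $SL_d(\R)$. Then $bD\subset CD$ for each of the boxes in question. By the Iwasawa decomposition, the law of $bk\Lambda$ is at most a constant times $\mu_d$. It therefore suffices to prove both bounds for a $\mu_d$-random lattice.

For $d\ge3$, (a) follows from Rogers' formula \cite{Ro}: the mean number of independent pairs of lattice vectors in $D\times D'$ is $\Vol D\,\Vol D'$. For $d=2$, unfold with respect to the first vector. It has intensity $d\xi/\zeta(2)$, and the lattice is then $\Z\xi+\Z(\xi^\perp/|\xi|^2+u\xi)$ with $u$ uniform in $[0,1]$. The vectors independent of $\xi$ lie on lines parallel to $\xi$, at signed distances $n/|\xi|$ from the origin, $n\neq0$. The mean number of them in $D'$ is $|\xi|^{-1}$ times the total length of the corresponding chords. Chord length is nonincreasing in $|n|$, so this is at most $\Vol D'$.

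In (b) we may take $s=0$, by invariance of $\mu_d$. If $d\ge3$, the number of points in $[-Q,Q]^d$ is $O(Q^d)$ times the number in $[-1,1]^d$. The latter is in $L^p(\mu_d)$ for $p<d$ \cite[Lemmas 3.1 and 3.10]{EMM}. If $d=2$, either the lattice points in the square span the plane, and there are $O(Q^2)$ of them, or at most two are primitive.
\end{proof}

In dimension $2$ only, we shall also use a consequence of the theorems of Ratner and Shah.

\begin{theorems}[{Marklof and Str\"ombergsson \cite[Theorem 9]{MS}}]
Let $\Lambda,\Lambda'\in\mathscr S_2$ be unrelated, and let $b_M=\mathrm{diag}(M,1/M)$. As $M\to\infty$, the law of $(b_Mk\Lambda,b_Mk\Lambda')$ converges weakly to $\mu_2\otimes\mu_2$.
\end{theorems}

\subsection{Speeds and decorrelation}

For $Z\in\mathfrak{so}(d)$ and a function $G$ on $K$, let $ZG(k)$ be the derivative of $G(e^{\tau Z}k)$ at $\tau=0$. The matrices $e_i\wedge e_j$, $i<j$, are called \emph{elementary} for the frame.

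\begin{defi}
For $s\in\fa$, $y\in\R^d$ and $Z\neq0$, consider the numbers
\begin{equation}\label{coeff}
|Z_{ij}|\,e^{s_i-s_j}\quad(i\ne j),\qquad |(Zy)_i|\,e^{s_i}.
\end{equation}
Let $\rho_Z(s,y)$ be the largest of them. The pair $(s,y)$ is \emph{$Z$-regular} if one of them is at least $e^\Delta$ times each of the others. The \emph{speed} $\rho(s,y)$ is the maximum of $\rho_Z(s,y)$ over elementary $Z$.
\end{defi}

The forms $s_i-s_j$ and $s_i$ are nonzero and pairwise distinct on $\fa$. Consequently, for given $Z$ and $y$, the pair $(s,y)$ is $Z$-regular for $s$ outside $O(1)$ slabs. For the same reason, $\{s:|\log\rho(s,y)-c|\le\Delta\}$ is covered by $O(1)$ slabs. Note also that $\rho_Z\ll\|Z\|\rho$.

Let $\cP$ be the set of primitive vectors of $\Lambda$ in a fixed residue class $\mathfrak r$ modulo $q_0\Lambda$, and let $\kappa$ be its density in $\R^d$. Call a smooth function $f$ \emph{tame} if, for a fixed $C$, it is supported where $T^{-C}\le|\eta_j|\le T^C$ for all $j$, and its derivatives of order at most $d+2$ are bounded by $T^C$. For tame $f$, for $s_1\le\dots\le s_d$ and for any $y$, put
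\begin{equation}\label{defF}
F(k)=\sum_{\xi\in k\cP}f(a_s^{-1}\xi)\,e(\langle y,\xi\rangle),\qquad \langle F\rangle=\kappa\int f(\eta)\,e(\langle a_sy,\eta\rangle)\,d\eta .
\end{equation}
Differentiating termwise and using Lemma \ref{pairs}(b), we get
\begin{equation}\label{norms}
\|F\|_{5/2}\le T^{O(1)},\qquad \|ZF\|_2\le T^{O(1)}\rho_Z(s,y).
\end{equation}
These bounds remain true if the terms of the sums are replaced by their moduli.

\begin{prop}\label{decor}
If $(s,y)$ is $Z$-regular, then for every $G\in C^1(K)$,
\[
\big|\E[FG]-\langle F\rangle\,\E G\big|\ll e^{-c\Delta}\Big(\|G\|_2+\frac{e^\Delta\|ZG\|_2}{\rho_Z(s,y)}\Big),
\]
with $c>0$, uniformly in $s$ and $y$.
\end{prop}

\begin{proof}
Write $a=a_s$, $\rho=\rho_Z(s,y)$ and $\tau_0=e^{\Delta/2}/\rho$. Let $\mathcal AF(k)$ be the mean of $F(e^{\tau Z}k)$ over $0\le\tau\le\tau_0$. By invariance of Haar measure,
\[
|\E[(F-\mathcal AF)G]|\le\tau_0\|F\|_2\|ZG\|_2,
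\]
which is acceptable. It remains to show that $\|\mathcal AF-\langle F\rangle\|_2$ is negligible. By \eqref{norms} and H\"older's inequality, it is enough to do so for the $L^1$ norm.

\emph{Passage to the dual lattice.} M\"obius inversion gives $F=\sum_q\mu(q)F_q$, where $F_q$ is the sum \eqref{defF} with $q\Lambda\cap\mathfrak r$ in place of $\cP$. By Lemma \ref{box} for centred boxes, $\|F_q\|_1\le T^{O(1)}q^{-d}$. So we may restrict to $q\le q_1=e^{\alpha\Delta/16}$.

Let $\phi(z)=\int f(\eta)e(\langle z,\eta\rangle)\,d\eta$. The set $q\Lambda\cap\mathfrak r$ is periodic modulo $qq_0\Lambda$, and Poisson summation gives
\[
F_q=\beta_q(0)\phi(ay)+\Theta\phi,\qquad\text{where}\quad \Theta\Phi(k)=\sum_{0\ne x\in(qq_0)^{-1}\Lambda^*}\beta_q(x)\,\Phi\big(a(y-kx)\big).
\]
Here $\beta_q(0)$ is the density of $q\Lambda\cap\mathfrak r$, and $|\beta_q(x)|\le\beta_q(0)\ll q^{-d}$. Since $\sum\mu(q)\beta_q(0)=\kappa$, the constant terms add up to $\langle F\rangle$, with a negligible error. Since $\det a=1$, Lemma \ref{box} applied to $\Lambda^*$ gives, uniformly in $q$,
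\begin{equation}\label{theta}
\|\Theta\Phi\|_1\ll(\Vol D)^\alpha\sup|\Phi|\quad\text{if $\Phi$ vanishes outside a box $D$ with $\Vol D\le1$.}
\end{equation}

\emph{Integration along the flow.} We have $Z\Theta\Phi=\Theta(\mathcal X\Phi)$, where $\mathcal X$ is the affine vector field $z\mapsto aZa^{-1}z-aZy$. The moduli of its coefficients are the numbers \eqref{coeff}. By regularity,
\[
\mathcal X=\pm\rho\,(\lambda\,\partial_i+\mathcal E),
\]
where $\lambda=1$ or $\lambda=z_j$ with $j\ne i$, and $\mathcal E$ is an affine field with coefficients at most $e^{-\Delta}$.

Because $f$ vanishes near $\eta_i=0$, we can write $\phi=\partial_i\Phi$, with $\Phi$ the transform of $f/(2\pi\ii\eta_i)$. Both $\Phi$ and $\nabla\Phi$ are bounded by $T^{O(1)}(1+|z|)^{-d-2}$. Put $\delta=e^{-\Delta/4}$ and $\Phi_1=\Phi\lambda/(\lambda^2+\delta^2)$. Since $\partial_i\lambda=0$,
\[
\phi=\pm\rho^{-1}\mathcal X\Phi_1-\mathcal E\Phi_1+\phi\,\frac{\delta^2}{\lambda^2+\delta^2}.
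\]
We estimate each term by cutting $\R^d$ into unit cubes and using \eqref{theta}. For the first,
\[
\rho^{-1}\|\mathcal AZ\Theta\Phi_1\|_1\le\frac{2\|\Theta\Phi_1\|_1}{\rho\tau_0}\le T^{O(1)}e^{-\Delta/2}\delta^{-1}.
\]
The second contributes at most $T^{O(1)}e^{-\Delta}\delta^{-2}$. In the third, the fraction is at most $\delta+\one_{|\lambda|\le\sqrt\delta}$, so it contributes at most $T^{O(1)}\delta^{\alpha/2}$. Thus $\|\mathcal A\Theta\phi\|_1\le T^{O(1)}e^{-\alpha\Delta/8}$, and the sum over $q\le q_1$ is negligible.
\end{proof}

\section{Study of the sum $S$}

\subsection{Statement of the problem}

A \emph{channel} $\iota$ consists of the following fixed data:
\begin{itemize}
\item an orthonormal frame, with its subspaces $V_p=\mathrm{span}(e_1,\dots,e_p)$;
\item a unimodular lattice $\Lambda_\iota$, and a set $\cP_\iota\subset\Lambda_\iota$ as in Section 3.2, of density $\kappa_\iota>0$;
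\item finitely many quadruples $(b_\nu,c_\nu,v_\nu,X_\nu)\in\R\times\R_{>0}\times\R^d\times\R^d$.
\end{itemize}
We take a finite family of channels, any two of which are in one of these situations:
\begin{itemize}
\item[(i)] they have the same frame, the same lattice and disjoint sets $\cP_\iota$;
\item[(ii)] $d\ge3$, and they have the same lattice and different sequences $(V_p)$;
\item[(iii)] $d=2$, and they have the same frame and unrelated lattices.
\end{itemize}
Fix an even smooth function $\chi$ with $\one_{[-1,1]}\le\chi\le\one_{[-2,2]}$. Put $y_\nu=tv_\nu+X_\nu$ and, using in each channel its own coordinates,
\begin{equation}\label{defS}
S=\sum_\iota\sum_{\substack{\xi\in k\cP_\iota\\ \xi_d>0}}\frac{\one_{T\cC}(s(\xi))}{\Num\xi}\sum_\nu b_\nu\sum_{n\ne0}\frac{e(n\langle y_\nu,\xi\rangle)}{(2\pi\ii n)^d}\,\chi\Big(\frac{c_\nu n^d\Num\xi}{T}\Big).
\end{equation}
Call an integer vector $\omega=(\omega_\nu)$ \emph{$p$-trivial} if $\sum\omega_\nu v_\nu=0$ and $\sum\omega_\nu X_\nu\in V_p$. Let $\TT_{\iota,p}$ be the group of $\theta=(\theta_\nu)$, $\theta_\nu\in\TT$, annihilated by all $p$-trivial vectors, with its Haar probability $d\theta$.

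\begin{theorem}\label{model}
If $k$ has an absolutely continuous law, then $S/N$ converges in law to $\mathrm{Cauchy}(\sigma)$, where
\begin{equation}\label{scale2}
\sigma=\frac{2^{d-2}\pi}{d!}\sum_\iota\kappa_\iota\sum_{p=1}^{d-1}|\cC_p|\int_{\TT_{\iota,p}}\Big|\sum_\nu b_\nu B_d(\theta_\nu)\Big|\,d\theta\ \ge0 .
\end{equation}
\end{theorem}

Put $\Xi=N\Num\xi$. For $\epsilon>0$, let $S'_\epsilon$ be the sum \eqref{defS} with the extra factor $\chi(\epsilon\Xi)$, and let $S''_\epsilon=S-S'_\epsilon$.

We call $s\in\fa$ \emph{deep} if $s_1\ge-T+\Delta$, all $s_{j+1}-s_j$ and all $|s_j|$ are at least $\Delta$, and the numbers $s_j-s_i$ ($i<j$) are at least $3\Delta$ apart. The deep points fill $T\cC$ up to $O(1)$ slabs.

\subsection{Removing the large denominators}

\begin{prop}\label{small}
$S''_\epsilon$ is the sum of a term $o_\PP(N)$ and a term of $L^2$ norm at most $(C\sqrt\epsilon+o(1))N$, where $C$ does not depend on $\epsilon$.
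\end{prop}

\begin{proof}
Fix $\iota$ and $\nu$, and write $y=y_\nu$. Only $|n|\le T^2$ can contribute. Let $\Sigma$ be the set of deep $s\in\fa_\Z$ such that, for all these $n$, the pair $(s,ny)$ is $Z$-regular for every elementary $Z$, and $e^{s_1}|n\langle y,e_1\rangle|\notin[e^{-\Delta},e^\Delta]$. Since $\log|n|=o(\Delta)$, these conditions remove only $O(1)$ slabs.

Choose $\psi\ge0$ in $C_c^\infty(\fa)$ whose translates by $\fa_\Z$ sum to $1$. By Lemma \ref{slab}, replacing $\one_{T\cC}$ by $\sum_{s\in\Sigma}\psi(\cdot-s)$ costs $o_\PP(N)$. The resulting sum is $b_\nu\sum_n(2\pi\ii n)^{-d}\sum_{s\in\Sigma}F_s$. Here $F_s$ is given by \eqref{defF}, with $ny$ in place of $y$ and with the tame function
\[
f(\eta)=\one_{\eta_d>0}\,\frac{\psi(s(\eta))}{\Num\eta}\,\big(1-\chi(\epsilon N\Num\eta)\big)\,\chi\Big(\frac{c_\nu n^d\Num\eta}T\Big).
\]
As $\sum|n|^{-d}<\infty$, it suffices to show that $\|\sum_sF_s\|_2^2\le(C\epsilon+o(1))N^2$, uniformly in $n$.

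Each $\langle F_s\rangle$ is negligible. If $e^{s_1}|n\langle y,e_1\rangle|<e^{-\Delta}$, this is because $f$ is odd in $\eta_1$. Otherwise it follows by an integration by parts in $\eta_1$.

Suppose that $\rho(s,ny)\ge e^\Delta\rho(s',ny)$. Apply Proposition \ref{decor} to $F_s$ and $G=\overline{F_{s'}}$, with the elementary $Z$ that realises $\rho(s,ny)$. By \eqref{norms}, $\E[F_s\overline{F_{s'}}]$ is negligible. The same holds with $s$ and $s'$ exchanged.

There remain $O(N^2\Delta/T)$ pairs $(s,s')$, for which we expand the product and take moduli. On the part of its support where $|\Num\eta|\asymp v$, the function $f$ is $O(1/v)$, and this part lies in a centred cube of volume $O(v)$. We need $O(\log T)$ dyadic values of $v$, all $\gg1/(\epsilon N)$. Two distinct primitive vectors with $\xi_d>0$ are independent. So, by Lemma \ref{pairs}(a), the terms with distinct vectors contribute $O(\log^2T)$ for each pair $(s,s')$. Equal vectors occur only for the $O(N)$ pairs with $|s-s'|\ll1$, and by Lemma \ref{box} they contribute $O(\sum_v1/v)=O(\epsilon N)$ for each. The total is $O(\epsilon N^2)+o(N^2)$.
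\end{proof}

\subsection{Pairs of small denominators}

Fix $\epsilon,\delta\in(0,1)$. Let $\ell=\lceil1/\delta\rceil$ and $\mathcal Q=\{s\in\fa:0<s_i<\ell\text{ for }i<d\}$. In each channel, fix a finite set $\Omega\ni0$ of integer vectors $\omega$, and put $y_\omega=\sum\omega_\nu y_\nu$.

A \emph{cell} is a pair $j=(\iota,s)$ where $s\in\ell\fa_\Z$ is deep and, in the frame of $\iota$, the pair $(s,y_\omega)$ is $Z$-regular for every $\omega\in\Omega$ and every $Z$ that is elementary for some channel. Again only $O(1)$ slabs are removed. Put
\[
\cZ_j=\{\xi\in k\cP_\iota:\ \xi_d>0,\ s(\xi)\in s+\mathcal Q,\ \delta/2\le|\Xi|\le4/\epsilon\},\qquad W_j=\#\cZ_j .
\]
For $\xi\in\cZ_j$ we have $|\xi_i|\asymp N^{-1/d}e^{s_i}$. Hence $\E W_j\ll1/N$.

\begin{prop}\label{nocluster}
We have $\E[W_j(W_j-1)]\ll N^{-2}$. For $j\ne j'$ we have $\E[W_jW_{j'}]\ll N^{-2}+r_{jj'}$, where $r_{jj'}\ge0$ and $\sum_{j,j'}r_{jj'}\to0$.
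\end{prop}

\begin{proof}
Let $j=(\iota,s)$ and $j'=(\iota',s')$. Lemma \ref{pairs}(a) gives the first bound. It also gives the second, with $r_{jj'}=0$, if $\iota=\iota'$ or in situation (i). For the other cases we shall use the fact that primitive vectors of norm $O(M)$ have directions at mutual distance $\gg M^{-2}$.

\medskip
$\bullet$ \emph{Situation (ii), when the frames are not reversed.} We say that the frames are \emph{reversed} if $e'_i=\pm e_{d+1-i}$ for all $i$. Let $\rho_Z$ and $\rho'_Z$ denote $\rho_Z(s,0)$ and $\rho_Z(s',0)$, each computed in its own frame. They are weighted supremum norms on $\mathfrak{so}(d)$.

Suppose that $\rho_Z\ge e^\Delta\rho'_Z$, or $\rho'_Z\ge e^\Delta\rho_Z$, for some $Z$ that is elementary for one of the two frames. Majorise $W_j$ and $W_{j'}$ by sums \eqref{defF} with $y=0$ and with nonnegative tame functions, supported in cubes of volume $O(1/N)$ and bounded by $1$. Proposition \ref{decor} and \eqref{norms} then give $\E[W_jW_{j'}]\ll N^{-2}$.

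We show that such a $Z$ exists for large $t$. If not, the two norms agree on all of $\mathfrak{so}(d)$ up to a factor $O(e^\Delta)$. List the two elementary bases as $(Z_m)$ and $(Z'_m)$, by increasing norms $\rho_m=\rho_{Z_m}$ and $\rho'_m=\rho'_{Z'_m}$. The span of $Z'_1,\dots,Z'_m$ contains a unit vector orthogonal to $Z_1,\dots,Z_{m-1}$. Hence $\rho_m\ll e^\Delta\rho'_m$, and symmetrically $\rho'_m\ll e^\Delta\rho_m$. It follows that $\rho_{Z'_m}\ll e^{2\Delta}\rho_m$.

Now $\rho_{m+1}\ge e^{3\Delta}\rho_m$, because $s$ is deep, and the frames are fixed. So $Z'_m$ lies in the span of $Z_1,\dots,Z_m$. By orthogonality, $Z'_m=\pm Z_m$ for every $m$. The frames therefore have the same coordinate planes, and since $d\ge3$ they have the same axes: $e'_i=\pm e_{\pi(i)}$ for a permutation $\pi$. Among any three indices, the extreme pair is the one with the largest norm, in both frames. So $\pi$ preserves betweenness, and it is the identity or the reversal. Both are excluded.

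\medskip
$\bullet$ \emph{Situation (ii), when the frames are reversed.} Work in the frame of $\iota$, and write $\Lambda$ for the common lattice. Vectors $km\in\cZ_j$ and $km'\in\cZ_{j'}$ have $i$-th coordinates of sizes
\[
l_i=N^{-1/d}e^{s_i},\qquad l'_i=N^{-1/d}e^{s'_{d+1-i}}.
\]
Put $M=l_d$, $M'=l'_1$ and $\varrho=\max_il_il'_i$. By symmetry, assume $M\le M'$. Then
\begin{equation}\label{mm}
|m|\asymp M,\qquad|m'|\asymp M',\qquad|\langle m,m'\rangle|\ll\varrho=o(MM').
\end{equation}

We first bound the probability for a given pair $(m,m')$. As $d\ge3$, the pair $(u,u')=(km/|m|,km'/|m'|)$ is distributed like two independent uniform unit vectors, conditioned on the value of $\langle u,u'\rangle$. This value is $o(1)$, where the density of the scalar product is $\asymp1$. In the coordinates $u_1,\dots,u_{d-1},u'_2,\dots,u'_d$, the event lies in a product set of volume $O(N^{-2}(MM')^{-d})$.

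Let $i$ realise $\varrho$. If $i<d$, then on this set
\[
\frac{\partial\langle u,u'\rangle}{\partial u_i}=u'_i-\frac{u'_du_i}{u_d}=(1+o(1))\,u'_i .
\]
So, in the coarea formula, the range $l_i/M$ of $u_i$ is replaced by $O(M'/l'_i)$. If $i=d$, use $u'_d$ in the same way. In both cases the probability is $O(N^{-2}(MM')^{1-d}\varrho^{-1})$.

We now count the primitive pairs satisfying \eqref{mm}. Fix $m$. Cutting into layers and taking differences, we see that the number of $m'$ is $O(1+\varrho)$ times the number of points of $\Lambda$ in $\{|x|\le CM',\ |\langle m,x\rangle|\le1\}$. Majorise the indicator of this set by a nonnegative Schwartz function whose Fourier transform is $O(M'^{d-1}/M)$ and is supported in $\{|x|\le CM,\ \dist(x,\R m)\le1/M'\}$. By Poisson summation, the number of pairs is
\[
\ll(1+\varrho)\frac{M'^{d-1}}M\,\#\big\{(m,x):\ x\in\Lambda^*,\ |x|\le CM,\ \dist(x,\R m)\le1/M'\big\}.
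\]
For $x=0$ there are $O(M^d)$ vectors $m$. For $x\ne0$, the vector $m$ makes an angle $O(1/(M|x|))$ with $\pm x$, which leaves $O((M/|x|)^{d-1})$ choices. The sum over $x$ is again $O(M^d)$. So there are $O((1+\varrho)(MM')^{d-1})$ pairs, and
\[
\E[W_jW_{j'}]\ll N^{-2}+N^{-2}\varrho^{-1}.
\]
The vector $(s_i+s'_{d+1-i})_i$ belongs to $\fa_\Z$, so its largest entry is comparable to its norm. Hence $\sum_{s'}\varrho^{-1}\ll N^{2/d}$. The terms $r_{jj'}=N^{-2}\varrho^{-1}$ thus have total $O(N^{2/d-1})$, which tends to $0$.

\medskip
$\bullet$ \emph{Situation (iii).} Assume $s_2\le s'_2$, and put $M=N^{-1/2}e^{s_2}$ and $R=e^{s'_2-s_2}$. If $km\in\cZ_j$ and $km'\in\cZ_{j'}$, then $|m|\asymp M$ and $|m'|\asymp RM$. The angles of $km$ and $km'$ with $e_2$ are $O(1/(NM^2))$ and $O(1/(NR^2M^2))$. So each $m$ has $O(1+R^2/N)$ possible partners $m'$, and each pair has probability $O(1/(NR^2M^2))$. If $\beta M^2$ is the number of $m$ that have a partner, then $\beta\ll1$ and
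\[
\E[W_jW_{j'}]\ll N^{-2}+r_{jj'},\qquad r_{jj'}=\beta N^{-1}R^{-2}.
\]
By dominated convergence, it suffices to prove that $\beta\to0$ for each fixed $R$, uniformly in $s$. Note that $M\to\infty$ uniformly, since $s$ is deep.

To each $m$ with a partner $m'$, attach the arc of those $k$ for which $km$ is within angle $cM^{-2}$ of $e_2$. For small $c$ these arcs are disjoint, and their total measure is $\asymp\beta$. On such an arc, $b_Mkm$ and $b_Mkm'$ lie in a fixed closed disc, and their determinant is $O(1/N)$. Let $E_\gamma\subset\mathscr S_2^2$ be the closed set of pairs of lattices having nonzero vectors in this disc with determinant at most $\gamma$ in modulus. The theorem of Marklof and Str\"ombergsson gives $\limsup\beta\ll(\mu_2\otimes\mu_2)(E_\gamma)$ for every $\gamma>0$. As $\gamma\to0$, the sets $E_\gamma$ decrease to the null set $E_0$.
\end{proof}

\subsection{Poisson behaviour and proof of Theorem \ref{model}}

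Smooth densities are dense in $L^1(K)$, so we may assume that $k$ has a smooth density $g$. Fix $u\in\R$, and put
\[
\theta(\xi)=(\langle y_\nu,\xi\rangle)_\nu,\qquad \Gamma_\iota(\theta)=-\frac1{d!}\sum_\nu b_\nu B_d(\theta_\nu),\qquad H^0_\iota(\Xi,\theta)=\exp\Big(\frac{\ii u\,\chi(\epsilon\Xi)\,\Gamma_\iota(\theta)}\Xi\Big).
\]
Recall that $\sum_{n\neq0}(2\pi\ii n)^{-d}e(nx)=-B_d(x)/d!$. For $|\Xi|\le2/\epsilon$, the cutoff in \eqref{defS} equals $1$ whenever $|n|\le\sqrt T$. The double sum over $\nu$ and $n$ is then $\Gamma_\iota(\theta(\xi))+o(1)$, uniformly. By Lemma \ref{box}, the mean number of $\xi$ with $|\Xi|\le x$ and with $s(\xi)$ in a given unit cube is $O(x/N)$. In particular, the sum of $1/|\Xi|$ over the terms of $S'_\epsilon$ is bounded in probability. Therefore
\begin{equation}\label{prod}
e^{\ii uS'_\epsilon/N}-\prod_{\iota}\prod_{\xi}H^0_\iota(\Xi,\theta(\xi))\longrightarrow0\quad\text{in probability},
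\end{equation}
where $\xi\in k\cP_\iota$, $\xi_d>0$ and $s(\xi)\in T\cC$.

Next we smooth this product. Choose smooth functions $\psi_1,\psi_2$ with values in $[0,1]$, as follows. The function $\psi_1(\Xi)$ is supported in $\delta/2\le|\Xi|\le4/\epsilon$ and equals $1$ on $\delta\le|\Xi|\le2/\epsilon$. The function $\psi_2$ has compact support in $\mathcal Q$ and equals $1$ at distance at least $1$ from the boundary. Let $\bar\psi_2=1-O(\delta)$ be its mean over $\mathcal Q$. Let
\[
H_\iota(\Xi,\theta)=\sum_{\omega\in\Omega}H_{\iota,\omega}(\Xi)\,e(\langle\omega,\theta\rangle)
\]
be a Fej\'er mean of $H^0_\iota$ in $\theta$, within $\delta$ of $H_\iota^0$ on the support of $\psi_1$. Then $|H_\iota|\le1$. This choice fixes $\Omega$, and hence the cells. For $j=(\iota,s)$, put $\psi_j(\xi)=\psi_1(\Xi)\psi_2(s(\xi)-s)$. For $|z|\le1$, put
\[
\Pi(z)=\prod_j\prod_{\xi\in\cZ_j}\Big(1+\psi_j(\xi)\big(zH_\iota(\Xi,\theta(\xi))-1\big)\Big).
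\]
We compare $\Pi(1)$ with \eqref{prod}, factor by factor. Among the vectors with $|\Xi|\le4/\epsilon$, consider those with $|\Xi|<\delta$, or with $s(\xi)$ in a removed slab or near the boundary of a cell. Their mean number is $O(\delta/\epsilon)+o(1)$. Every other factor changes by at most $\delta$. Hence
\begin{equation}\label{approx}
\limsup_{t\to\infty}\E\big|e^{\ii uS'_\epsilon/N}-\Pi(1)\big|\ll\delta/\epsilon ,
\end{equation}
with a constant independent of $\delta$.

\begin{prop}\label{poisson}
For $|z|<1$ and for $z=1$,
\[
\E[g\Pi(z)]\to\exp\Big(2^{d-2}\bar\psi_2\sum_{\iota,p}\kappa_\iota|\cC_p|\int_{\TT_{\iota,p}}\int_\R\psi_1(\Xi)\big(zH_\iota(\Xi,\theta)-1\big)\,d\Xi\,d\theta\Big).
\]
\end{prop}

\begin{proof}
The left side is holomorphic in $z$ and bounded on the unit disc. Also $|\Pi(1)-\Pi(z)|\le|1-z|\sum W_j$, and $\sum W_j$ has bounded mean. By Vitali's theorem, it suffices to treat small $z$. We assume that $|z|\sum_\omega\sup|H_{\iota,\omega}|\le1$, the suprema being taken over the support of $\psi_1$.

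We apply Lemma \ref{telescope} to the modes $i=(j,\omega)$, with
\[
h_i(\xi)=\psi_j(\xi)\big(zH_{\iota,\omega}(\Xi)-\one_{\omega=0}\big)\,e(\langle y_\omega,\xi\rangle).
\]
Order the modes by increasing speed $\rho_i=\rho(s,y_\omega)$, placing those with $\omega=0$ first in case of a tie. Since $\rho(s,y)\ge\rho(s,0)$, the first mode of each cell is $(j,0)$. So every factor of $\Pi_A^j$ is either $1$, or of the form $1-\psi_j+\psi_jw$ with $|w|\le1$. Its modulus is at most $1$. Let $A_i$ be the set of modes of speed at most $e^{-\Delta}\rho_i$.

$\bullet$ (h1). The cells of $J_i$ lie in $O(1)$ slabs, so $\#J_i\ll N\Delta/T$.

$\bullet$ (h2). The sum involves $o(N^2)$ pairs of cells, each $O(1)$ times. It tends to $0$ by Proposition \ref{nocluster}.

$\bullet$ (h3). The sum $F_i$ has the form \eqref{defF}, with a tame function. Put $p_i=\langle F_i\rangle=O(1/N)$. Let $Z$ be the elementary matrix that realises $\rho_i$, and note that $\rho_i\ge e^\Delta$. Apart from $g$, all factors of $G_i$ have modulus at most $1$, and they involve only modes of $A_i$. The Leibniz rule and \eqref{norms} give $\|ZG_i\|_2\le T^{O(1)}e^{-\Delta}\rho_i$. By Proposition \ref{decor}, $\E[F_iG_i]-p_i\E G_i$ is negligible.

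It remains to compute $\sum p_i$. Let $s\in T\cC_p$ be deep. If $\omega$ is $p$-trivial, then $y_\omega$ is a fixed vector of $V_p$, so $|a_sy_\omega|\ll e^{-\Delta}$. We may then drop the exponential in $p_i$.

Otherwise $|a_sy_\omega|\gg e^\Delta$. Indeed, either $|y_\omega|\gg t$, and we use $s_1\ge-T+\Delta$; or $y_\omega$ is a fixed vector outside $V_p$, and we use $s_{p+1}\ge\Delta$. In this case $p_i$ is negligible, by an integration by parts.

Keeping only the $p$-trivial terms of $H_\iota$ amounts to averaging it over $\TT_{\iota,p}$. On each orthant, $d\xi=N^{-1}d\Xi\,ds_1\cdots ds_{d-1}$. There are $2^{d-2}$ orthants with $\xi_d>0$ for each sign of $\Xi$. Finally, the cells of a channel with $s\in T\cC_p$ have total volume $(|\cC_p|+o(1))N$. This gives the stated exponent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Take $z=1$, let $\delta\to0$, and use \eqref{approx}. Since $\chi$ is even, we obtain
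\[
\lim_{t\to\infty}\E[ge^{\ii uS'_\epsilon/N}]=\exp\Big(-2^{d-2}\sum_{\iota,p}\kappa_\iota|\cC_p|\int_{\TT_{\iota,p}}\int_\R\Big(1-\cos\frac{u\chi(\epsilon\Xi)\Gamma_\iota(\theta)}\Xi\Big)\,d\Xi\,d\theta\Big).
\]
By \eqref{cauchy} and dominated convergence, this tends to $e^{-\sigma|u|}$ as $\epsilon\to0$. By Proposition \ref{small}, replacing $S'_\epsilon$ by $S$ changes the characteristic function by $O(\sqrt\epsilon)+o(1)$.
\end{proof}

\section{Asymptotic study of $\cR$}

We now fix $P$, $X$ and $L$, and write $P_t=tP+X$. For each direction $V$ of a flag, choose a positively oriented orthonormal frame with $e_j=\pm n_j$. Then $\varepsilon_\bF=\prod\langle n_j,e_j\rangle$ for all $\bF\parallel V$. In the coordinates of this frame, put
\[
w(\xi)=\prod_{j=1}^d\frac{\xi_j}{\xi_1^2+\dots+\xi_j^2},\qquad A_V(\xi)=\sum_{\bF\parallel V}\varepsilon_\bF\,e(\langle tv_\bF+X,\xi\rangle).
\]
The next three subsections prove the following reduction.

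\begin{prop}\label{reduce}
We have
\[
\cR(P_t,kL)=\frac1{(2\pi\ii)^d}\sum_V\ \sum_{0\ne\xi\in kL^*}\one_{T\cC}(s(\xi))\,\frac{A_V(\xi)}{\Num\xi}\,\chi\Big(\frac{\Num\xi}T\Big)+o_\PP(N).
\]
\end{prop}

\subsection{Smoothing and expansion over the flags}

Let $\varphi$ be a radial Schwartz function such that $\hat\varphi$ is supported in the unit ball and equals $1$ near $0$. Put $\varphi_t(x)=t^{d^2}\varphi(t^dx)$. Let $\mathcal H$ be the union of the facets of the convex pieces of $P_t$. Then
\[
|\one_{P_t}-\one_{P_t}*\varphi_t|(x)\ll\big(1+t^d\dist(x,\mathcal H)\big)^{-2d}.
\]
For $m\ge0$, the $2^mt^{-d}$-neighbourhood of $\mathcal H$ is covered by $O(1)$ boxes, in suitable frames, of volume $O(2^{md}/t)$. By Lemma \ref{box}, the sum of the left side over $kL\setminus\{0\}$ has mean $O(t^{-\alpha})$. The origin contributes $O(1)$.

Applying the divergence theorem $d$ times, from $F_d$ down to $F_0$, gives the flag expansion used by Skriganov \cite{Sk}:
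\[
\int_{P_t}e(\langle x,\xi\rangle)\,dx=(2\pi\ii)^{-d}\sum_Vw(\xi)A_V(\xi).
\]
It holds whenever $\xi$ is orthogonal to no edge. By Poisson summation,
\begin{equation}\label{fourier}
\cR(P_t,kL)=(2\pi\ii)^{-d}\sum_V\ \sum_{0\ne\xi\in kL^*}w(\xi)A_V(\xi)\hat\varphi(\xi/t^d)+o_\PP(N).
\end{equation}

\subsection{Removing the terms where $\Num\xi$ is large}

We show that we may insert the factor $\chi(\Num\xi/T)$ in \eqref{fourier}. Fix a flag, and put $y=tv_\bF+X$. Decompose
\[
w(\xi)\,\hat\varphi(\xi/t^d)\,\big(1-\chi(\Num\xi/T)\big)
\]
by a smooth, even, dyadic partition of unity in each coordinate. The piece indexed by $n\in\Z^d$ is $v^{-1}f_n(a^{-1}\xi)$, where $a=\mathrm{diag}(2^{n_j})$ and $v=\det a$. It vanishes unless $v\gg T$ and $2^{n_j}\ll t^d$ for all $j$. So there are $O(N)$ pieces for each value of $v$.

The functions $f_n$ are supported in $\{\frac12\le|\eta_j|\le2\}$, are odd in each variable, and have all their derivatives bounded uniformly in $n$ and $t$. The transforms $\phi_n(z)=\int f_n(\eta)e(\langle z,\eta\rangle)\,d\eta$ are therefore uniformly Schwartz and odd in each variable. By Poisson summation,
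\[
\sum_{\xi\in kL^*}v^{-1}f_n(a^{-1}\xi)\,e(\langle y,\xi\rangle)=\sum_{x\in kL}\phi_n(a(y-x)).
\]
Unit cubes in $z$ correspond to boxes of volume $1/v$ in $x$. By Lemma \ref{box}, the terms with $x\ne0$ have $L^1$ norm $O(v^{-\alpha})$, and their sum over $n$ is $O(NT^{-\alpha})$. The terms with $x=0$ add up to
\[
\ll\sum_{n\in\Z^d}\prod_j\min\big(|2^{n_j}y_j|,|2^{n_j}y_j|^{-1}\big)\ll1 .
\]
So the discarded part is $o(N)$ in $L^1$.

\subsection{Reduction to one chamber}

For each $V$ it remains to compare the functions
\[
w(\xi)A_V(\xi)\hat\varphi(\xi/t^d)\qquad\text{and}\qquad\one_{T\cC}(s(\xi))A_V(\xi)/\Num\xi
\]
on the set $|\Num\xi|\le2T$. There both are $O(1/|\Num\xi|)$ and vanish for $|\xi|>t^d$. By Lemma \ref{slab}, we may discard the slabs $|s_{j+1}-s_j|\le\Delta$ and $|s_1+T|\le\Delta$, where $s=s(\xi)$. Three cases are left.
\begin{itemize}
\item If $s\in T\cC$, then $w(\xi)\Num\xi=1+O(e^{-2\Delta})$. Also $|\xi|\ll Tt^{d-1}$, so $\hat\varphi(\xi/t^d)=1$.
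\item If $s_{j+1}<s_j-\Delta$ for some $j$, then $|w(\xi)\Num\xi|\le e^{-2\Delta}$.
\item If $s_1<-T-\Delta$, pair the two flags that differ only in their vertex. They have opposite signs, and their vertices differ by a multiple of $e_1$. Hence $|A_V(\xi)|\ll t|\xi_1|\ll Te^{-\Delta}$.
\end{itemize}
In each case the two functions differ by a negligible multiple of $1/|\Num\xi|$. By Lemma \ref{slab}, the total difference is $o_\PP(N)$. This proves Proposition \ref{reduce}.\qed

\subsection{Grouping by primitive vectors and proof of Theorem \ref{main}}

We identify the sum in Proposition \ref{reduce} with a sum $S$. Note that $s(c\xi)=s(\xi)$ for $c\ne0$.

Let $d\ge3$. Each nonzero vector of $kL^*$ is uniquely of the form $n\xi$, with $\xi$ primitive, $\xi_d>0$ and $n\ne0$. We obtain one channel for each $V$, with $\Lambda_\iota=L^*$ and $\kappa_\iota=1/\zeta(d)$. Its quadruples are $(\varepsilon_\bF,1,v_\bF,X)$ for $\bF\parallel V$. Any two channels are in situation (ii).

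Let $d=2$, and let $r_V$ be the rotation taking the frame of $V$ to the standard frame. Rotations commute. So the sum attached to $V$ is a sum over $k\Lambda_V$, where $\Lambda_V=r_VL^*$, in standard coordinates and with $r_Vv_\bF$, $r_VX$ in place of $v_\bF$, $X$. Group the directions $V$ into classes of related lattices, and choose one lattice $\Lambda$ in each class.

For $V$ in this class and $m\in\Lambda$ primitive, define $c_V(m)>0$ by $\R m\cap\Lambda_V=\Z\,c_V(m)m$. If $c\Lambda_V\subset\Lambda$ with $c>0$, then $c\,c_V(m)$ is the order of $m$ in $\Lambda/c\Lambda_V$. So, for a suitable $q_0$, all the $c_V(m)$ depend only on $m$ modulo $q_0\Lambda$. Take one channel for each class of directions and each residue class that contains primitive vectors. Its quadruples are
\[
\big(\varepsilon_\bF\,c_V^{-2},\ c_V^2,\ c_Vr_Vv_\bF,\ c_Vr_VX\big),\qquad V\text{ in the class},\ \bF\parallel V.
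\]
Any two channels are in situation (i) or (iii). If $(P,L)$ is not exceptional, each class is a single direction, and we take $q_0=c_V=1$.

\begin{proof}[Proof of Theorem \ref{main}]
We have shown that $\cR(P_t,kL)=S+o_\PP(N)$. Convergence to $0$ in probability persists under an absolutely continuous change of law. So Theorem \ref{model} gives the convergence, with the scale \eqref{scale2}.

In the non-exceptional case, the vector $(\vartheta(v_\bF)+U\one_{X\notin V_p})_{\bF\parallel V}$ is Haar distributed on $\TT_{\iota,p}$, as one sees from its Fourier coefficients. So \eqref{scale2} reduces to \eqref{scale}.

It remains to prove that $\sigma>0$. The group $\TT_{\iota,p}$ contains $(\langle v_\nu,\xi\rangle)_\nu$ for every $\xi\in\R^d$, and $B_d$ is continuous on $\TT$. If $\sigma=0$, then in every channel
\[
\sum_\nu b_\nu B_d(\langle v_\nu,\xi\rangle)=0\qquad\text{for all }\xi .
\]
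Near a generic $\xi$ the left side is a polynomial, and applying $\partial_1\cdots\partial_d$ gives $\sum_\nu b_\nu\Num v_\nu=0$. For the index $\nu$ attached to $\bF$, we have $b_\nu\Num v_\nu=\prod_j\langle v_\bF,n_j\rangle$. Sum over all channels if $d\ge3$, and over one channel in each class if $d=2$. We get
\[
\sum_\bF\prod_{j=1}^d\langle v_\bF,n_j\rangle=0 .
\]
But iterating the formula for the volume of a pyramid shows that this sum is $d!\Vol(P)$, a contradiction.
\end{proof}

\subsection{Random lattices and values of the scale}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $h$ be the density of $L$. By invariance of $\mu_d$, the characteristic function of the normalised error is
\[
\int_{\mathscr S_d}\int_Kh(kL)\,e^{\ii u\cR(P_t,kL)/N}\,dk\,d\mu_d(L).
\]
For almost every $L$, the function $k\mapsto h(kL)$ is integrable and $(P,L)$ is not exceptional. Indeed, for a planar rotation $r\ne\pm I$, the lattices related to their image under $r$ form countably many $SO(2)$-orbits. Theorem \ref{main} and dominated convergence give the first assertion. The second follows by conditioning on $X$.

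For $d=2$ we have $|\cC_1|=1$, and the constant in front of \eqref{scale} is $3/\pi$. For each of the two directions of a parallelogram, the sum over the flags is, up to sign,
\[
B_2(x+a+b)-B_2(x+a)-B_2(x+b)+B_2(x),
\]
with $x,a,b$ independent and uniform in $[0,1]$. Since $B_2''=2-2\delta_0$ on $\TT$, this equals $2(ab-I)$. Here $I$ is the overlap of two arcs of lengths $a$ and $b$ in uniform relative position.

The law of $|I-ab|$ is unchanged by passing to complementary arcs, so take $a\le b\le\frac12$. Then $I=a$ with probability $b-a$, $I$ has density $2$ on $(0,a)$, and $I=0$ otherwise. This gives $\mathbf E_x|I-ab|=2a(1-a)b(1-b)$, whose mean is $1/18$. Hence $\sigma(P)=2\cdot\frac3\pi\cdot\frac19=\frac2{3\pi}$.
\end{proof}

This value is twice the constant $1/(3\pi)$ in Kesten's theorem, as evaluated by Borda \cite{Bo}. Similarly, $\mathbf E|B_2(x)-B_2(x')|=1/12$ for independent uniform $x,x'$. So a convex $n$-gon with no parallel sides has $\sigma(P)=n/(4\pi)$.

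The exceptional case cannot be dropped from the last sentence of Theorem \ref{main}. Take $P=[-1,1]\times[-b,b]$ with $b$ irrational, and $X=0$. Let $\Gamma,\Gamma'$ be independent copies of $2(B_2(x)-B_2(x'))$. Then $\sigma(P,0)=\frac6\pi\mathbf E|\Gamma|=1/\pi$. For $L=\Z^2$, however, the two directions form a single channel. The vectors $(1,\pm b)$ and $(b,\pm1)$ are independent over $\Z$, so \eqref{scale2} gives $\sigma=\frac3\pi\mathbf E|\Gamma+\Gamma'|<1/\pi$.

\section{Conclusion}

For every polytope, every translation and every lattice, a random rotation is enough to produce a Cauchy law at the scale $(\log t)^{d-1}$. In particular, the exponent $d-1$ in Skriganov's bound is the true order of the error in probability. The limit does not depend on the lattice, except in the plane, when two edge directions differ by a rotation that takes the lattice to a related one.

We have not obtained a rate of convergence. Nor does Theorem \ref{main} answer the corresponding question of Dolgopyat and Fayad \cite{DFs} on toral translations with a fixed torus or a fixed starting point. There the lattice moves along a horosphere, and Lemma \ref{box} would need a substitute.

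\end{document}
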